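# Crepant resolutions as moduli of G-constellations beyond dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Craw–Ishii conjecture, now a theorem of Yamagishi, says that every projective crepant resolution of $\mathbb C^3/G$ is a moduli space of stable $G$-constellations. We prove the same statement in all dimensions for finite subgroups $G\subset \mathrm{Sp}(V)$, with an explicit stability parameter. More generally, every projective crepant partial resolution of $V/G$ is the normalization of the main component of such a moduli space, and every Procesi bundle is a universal family. The proof rotates $G$-constellations into modules over a symplectic reflection algebra. We also show that the statement is false for subgroups of $\mathrm{SL}_n(\mathbb C)$, for every $n\ge4$.

## 1. Introduction

Let $G\subset \mathrm{SL}(V)$ be finite, and put $X=V/G$ and $R=\mathbb CG$. A *$G$-constellation* is a $\mathbb C[V]\rtimes G$-module that is isomorphic to $R$ as a representation of $G$. Let $\Theta$ be the space of additive $\mathbb Q$-valued functions $\theta$ on representations of $G$ with $\theta(R)=0$. A constellation is *$\theta$-stable* if $\theta(U)>0$ for every nonzero proper submodule $U$, and *$\theta$-semistable* if $\theta(U)\ge0$ for all such $U$.

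Let $\mathcal M_\theta$ be the moduli scheme of semistable constellations and $\mathcal M^s_\theta$ its stable locus [Ki, CI]. We call $\theta$ *generic* if every semistable constellation is stable. In that case $\mathcal M_\theta$ is a fine moduli space. The *coherent component* $Y_\theta\subset\mathcal M_\theta$ is the reduced closure of the locus of free orbits, and $\widetilde Y_\theta$ is its normalization.

A *crepant partial resolution* is a projective birational morphism $\pi:Y\to X$ with $Y$ normal and $K_Y=\pi^*K_X$. All isomorphisms are over $X$. In a family of constellations on an $X$-scheme, $\mathbb C[X]$ is required to act through the structure map. A *Procesi bundle* on a crepant resolution is such a family $\mathcal P$ with $\operatorname{End}\mathcal P=\mathbb C[V]\rtimes G$ and $\operatorname{Ext}^{>0}(\mathcal P,\mathcal P)=0$.

We ask which crepant resolutions of $X$ are moduli spaces of constellations.

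### Previous results

In dimension two the minimal resolution is such a moduli space, by Kronheimer [Kr]. In dimension three, $\mathcal M_\theta$ is a crepant resolution for every generic $\theta$ [BKR, CI]. Craw and Ishii [CI] showed that every projective crepant resolution arises this way when $G$ is abelian. Ishii, Ito and Nolla de Celis stated the conjecture for all $G\subset \mathrm{SL}_3$ [IIN, Conjecture 1.4] and proved it for iterated Hilbert schemes. Yamagishi [Y2] proved it in full.

Much less was known in higher dimensions.

* For abelian groups, Yamagishi [Y1] gave a criterion in terms of families with indecomposable fibres. Becker and Terpereau [BT, Question 5.7(1)] asked whether every crepant resolution is a component of a moduli space of stable constellations.
* Haiman [H1] identified $\mathrm{Hilb}^n(\mathbb C^2)$ with the coherent component of $S_n\text{-Hilb}(\mathbb C^{2n})$. For wreath products he conjectured that the quiver-variety resolutions carry distinguished families of constellations and are moduli spaces of stable constellations [H2, Conjecture 7.2.13].
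* Bezrukavnikov and Kaledin [BK] constructed Procesi bundles on projective symplectic resolutions. They anticipated a moduli interpretation, but postponed the problem of finding the stability condition. Losev [Lo] classified the Procesi bundles on the quiver-variety resolutions for wreath products.
* For wreath products, Bellamy and Craw [BC] showed that all projective crepant resolutions are Nakajima quiver varieties. They record the moduli half of Haiman's conjecture as open.

### New results

**Theorem A.** *Let $G\subset \mathrm{Sp}(V)$ be any finite subgroup, $Y\to V/G$ a crepant partial resolution, and $L$ an ample line bundle on $Y$. Define $\theta$ from the degrees of $L$ by formula (4.2).*

1. *We have $Y\cong\widetilde Y_\theta$, and the normalization $Y\to Y_\theta$ is a homeomorphism.*
2. *If $Y$ is smooth, then $\theta$ is generic and $Y\cong\mathcal M_\theta$ as schemes.*
3. *If $Y$ is smooth and $\mathcal P$ is any Procesi bundle on $Y$, there is a generic $\theta'$ such that $Y\cong\mathcal M_{\theta'}$ with universal family $\mathcal P$.*

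Parts (2) and (3) solve the problem left in [BK] and prove the moduli half of Haiman's conjecture. For example, $\mathrm{Hilb}^n(\mathbb C^2)$ is the entire moduli scheme of $S_n$-constellations for $\theta(\rho)=-\chi_\rho((12))$.

Part (1) also applies when no smooth crepant resolution exists. It gives a uniform GIT construction of every $\mathbb Q$-factorial terminalization of every symplectic quotient singularity.

Theorem A rests on a comparison with symplectic reflection algebras. Let $S=\{s\in G:\operatorname{rk}(1-s)=2\}$, and let $\mathfrak c$ be the space of class functions on $G$ supported on $S$. For $a\in\mathfrak c$ put
$$\theta_a(\rho)=\sum_{s\in S}a(s)\chi_\rho(s).$$
Let $\Theta_S\subset\Theta$ consist of those $\theta_a$ that take rational values. Let $\mathcal X_a$ be the Calogero–Moser space of Etingof and Ginzburg [EG], recalled in §3.

**Theorem B.** *Let $G\subset \mathrm{Sp}(V)$ be finite and let $\theta=\theta_a\in\Theta_S$.*

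1. *The scheme $\mathcal M_\theta^s$ is smooth, irreducible and symplectic. There is a homeomorphism $Y_\theta\to\mathcal X_a$ taking $\mathcal M^s_\theta$ onto the smooth locus of $\mathcal X_a$.*
2. *The map $\widetilde Y_\theta\to X$ is a crepant partial resolution, and $\widetilde Y_\theta\to Y_\theta$ is a homeomorphism.*
3. *If $\mathcal X_a$ is smooth, then $\theta$ is generic and $\mathcal M_\theta=\widetilde Y_\theta$.*

Homeomorphisms refer to the classical topology. The symplectic hypothesis cannot be dropped from Theorem A.

**Theorem C.** *Let $G\subset \mathrm{SL}_4(\mathbb C)$ be the abelian group of order $96$ generated by*
$$\tfrac16(1,5,0,0),\qquad\tfrac18(0,0,1,7),\qquad\tfrac12(1,0,1,0).$$
*There is a projective crepant resolution $Y\to\mathbb C^4/G$ with the following properties.*

1. *$Y$ is not isomorphic to $\widetilde Y_\theta$ for any $\theta\in\Theta$, generic or not.*
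2. *Every family of constellations on $Y$ has a decomposable fibre. In particular, no such family induces a derived equivalence.*

*The same holds for $Y\times\mathbb C^{n-4}\to\mathbb C^n/G$ for every $n\ge4$.*

Thus dimension three is the exact limit of the Craw–Ishii statement for general subgroups of $\mathrm{SL}_n$.

**Method.** Kronheimer's construction is a hyperkähler quotient. In higher dimensions the equations $[B_x,B_y]=0$ are overdetermined and are not moment map equations. We show that their solutions nevertheless admit a hyperkähler rotation when $\theta\in\Theta_S$. The model for this is Verbitsky's theorem that a stable bundle with $SU(2)$-invariant first two Chern classes is hyperholomorphic [Ve]. Such a rotation between resolutions and Calogero–Moser spaces was known in examples; see the introduction of [EG].

## 2. An energy identity

In §§2–4, $G\subset \mathrm{Sp}(V)$ and $\dim V=2n$. Put $E=V^*$, with its symplectic form $\omega$. The group $G$ lies in a maximal compact subgroup of $\mathrm{Sp}(E)$. Hence there is a $G$-equivariant antilinear map $j:E\to E$ with $j^2=-1$ such that $\langle x,y\rangle=\omega(x,jy)$ is a Hermitian inner product. Give $R$ its standard inner product, and put $\langle u,v\rangle=\operatorname{tr}(uv^*)$ on $\operatorname{End}R$.

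Set
$$\mathbb B=\operatorname{Hom}_G(E,\operatorname{End}R),\qquad \mathbb W=\operatorname{Hom}_G(\wedge^2E,\operatorname{End}R).$$
Let $x_1,\dots,x_{2n}$ be an orthonormal basis of $E$. For $B\in\mathbb B$ write $B_i=B_{x_i}$ and $B_{i'}=B_{jx_i}$. The vectors $jx_i$ form another orthonormal basis. So in any sum over $i$ whose summand is bilinear in $(x_i,jx_i)$, we may substitute
$$(x_i,jx_i)\longmapsto(jx_i,-x_i).\tag{2.1}$$

For $A,B\in\mathbb B$ and $\Phi\in\mathbb W$ define
$$B^\dagger_{jx}=(B_x)^*,\qquad (A\cdot B)(x,y)=\tfrac12\big([A_x,B_y]+[B_x,A_y]\big),$$
$$\Phi^\dagger(x,y)=\Phi(jx,jy)^*,\qquad \Lambda\Phi=\sum_i\Phi(x_i,jx_i).$$
Both daggers are antilinear, and the product $A\cdot B\in\mathbb W$ is symmetric and bilinear. The definitions and (2.1) give
$$B^{\dagger\dagger}=-B,\quad (A\cdot B)^\dagger=-A^\dagger\cdot B^\dagger,\quad \Lambda(\Phi^\dagger)=(\Lambda\Phi)^*,\quad \Lambda(A\cdot B)=\sum_i[A_i,B_{i'}].\tag{2.2}$$

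Put
$$F(B)=B\cdot B,\qquad K(B)=B\cdot B^\dagger .$$
Then $F(x,y)=[B_x,B_y]$ and $K^\dagger=K$. Moreover
$$\Lambda K=\mu(B):=\sum_i[B_i,B_i^*]$$
is the usual real moment map. Define a Hermitian form on $\mathbb W$, in general indefinite, by
$$q(\Phi,\Psi)=\sum_{i,k}\langle\Phi(x_i,x_k),\Psi(x_i,x_k)\rangle-\tfrac12\langle\Lambda\Phi,\Lambda\Psi\rangle .$$
We write $q(\Phi)=q(\Phi,\Phi)=\|\Phi\|^2-\frac12\|\Lambda\Phi\|^2$. This form is positive definite on $\ker\Lambda$.

**Lemma 2.1.** *For every $B\in\mathbb B$ we have $q(F)=2q(K)$.*

*Proof.* Put $T(a,b,c,d)=\operatorname{tr}([a,b][c,d])$. The Jacobi identity gives
$$T(a,b,c,d)=T(a,c,b,d)-T(a,d,b,c).\tag{2.3}$$
Let $N=\sum_{i,k}\|[B_i,B_k^*]\|^2$. Applying (2.3) to $(B_i,B_i^*,B_k,B_k^*)$ and summing gives
$$\|\Lambda K\|^2=N-\|F\|^2.\tag{2.4}$$

Write $C=B^\dagger$, so that $B_k^*=C_{k'}$ and $C_i^*=-B_{i'}$. Since $2K(x_i,x_k)=[B_i,C_k]-[B_k,C_i]$, we have $2\|K\|^2=N-\operatorname{Re}P$, where
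$$P=\sum_{i,k}\langle[B_i,C_k],[B_k,C_i]\rangle=-\sum_{i,k}T(B_i,C_k,B_{i'},C_{k'}).$$
Also $\Lambda F=\sum_i[B_i,B_{i'}]$ and $(\Lambda F)^*=-\sum_k[C_k,C_{k'}]$. Applying (2.3), and then (2.1) in the index $k$, we get
$$\|\Lambda F\|^2=-\sum_{i,k} T(B_i,C_k,B_{i'},C_{k'})+\sum_{i,k} T(B_i,C_{k'},B_{i'},C_k)=2P.$$
Hence $2\|K\|^2=N-\frac12\|\Lambda F\|^2$. Subtracting (2.4) proves the lemma. ∎

For $s\in S$, the decomposition $E=\operatorname{im}(1-s)\oplus E^s$ is orthogonal and $j$-stable. Let $\omega_s$ be the form that equals $\omega$ on the first summand and has radical $E^s$. For $c\in\mathfrak c$ put
$$\kappa_c=\tfrac12\sum_{s\in S}c(s)\,\omega_s\otimes s\in\mathbb W,\qquad z_c=\Lambda\kappa_c=\sum_{s\in S}c(s)s .$$

**Proposition 2.2.** *For all $B\in\mathbb B$ and $b,c\in\mathfrak c$,*
$$q\big(F(B)-\kappa_c\big)=2\,q\big(K(B)-\kappa_b\big).\tag{2.5}$$

*Proof.* By Lemma 2.1, it suffices to show that each $\kappa_c$ is $q$-orthogonal to every product $A\cdot B$ and to every $\kappa_b$. The formula for $q$ also makes sense for non-equivariant forms, so we may treat one $s\in S$ at a time.

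Choose the basis so that $x_1$ and $x_2=jx_1$ span $\operatorname{im}(1-s)$. For any $\Phi$,
$$q(\Phi,\omega_s\otimes s)=\operatorname{tr}\big((2\Phi(x_1,x_2)-\Lambda\Phi)s^{-1}\big)=-\sum_{i\ge3}\operatorname{tr}\big(\Phi(x_i,jx_i)s^{-1}\big).$$
For $i\ge3$, both $x_i$ and $jx_i$ lie in $E^s$.

If $x,y\in E^s$, then $A_x$ and $B_y$ commute with $s$, so $\operatorname{tr}([A_x,B_y]s^{-1})=0$. This settles the case $\Phi=A\cdot B$.

Now take $\Phi=\omega_t\otimes t$. If $t\ne s$, then $\operatorname{tr}(ts^{-1})=0$, because $R$ is the regular representation. If $t=s$, then $\omega_s$ vanishes on $E^s$. ∎

Define
$$\Sigma(c,b)=\{B\in\mathbb B:F(B)=\kappa_c,\ \mu(B)=z_b\},$$
$$T_B=\{A\in\mathbb B:A\cdot B=0,\ \Lambda(A\cdot B^\dagger)=0\}.$$
The equation $\mu=z_b$ prescribes only the contraction $\Lambda K$. The identity (2.5) shows that on $\Sigma(c,b)$ it determines all of $K$.

**Corollary 2.3.** *If $B\in\Sigma(c,b)$, then $K(B)=\kappa_b$ and*
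$$T_B=\{A\in\mathbb B:A\cdot B=A\cdot B^\dagger=0\}.\tag{2.6}$$
*In particular, $T_B$ is stable under $\dagger$.*

*Proof.* The left side of (2.5) vanishes, and $K(B)-\kappa_b\in\ker\Lambda$. Hence $K(B)=\kappa_b$.

Let $A\in T_B$ and put $\Psi=A\cdot B^\dagger$. For real $t$,
$$F(B+tA)-\kappa_c=O(t^2),\qquad K(B+tA)-\kappa_b=t(\Psi+\Psi^\dagger)+O(t^2).$$
Comparing coefficients of $t^2$ in (2.5) gives $q(\Psi+\Psi^\dagger)=0$. Since $\Psi+\Psi^\dagger\in\ker\Lambda$, it is zero. Replacing $A$ by $\sqrt{-1}\,A$ gives $\Psi-\Psi^\dagger=0$. Thus $\Psi=0$, which proves (2.6). The last assertion follows from (2.2). ∎

## 3. Proof of Theorem B

### Calogero–Moser spaces

The symplectic reflection algebra at $t=0$ is
$$\mathsf H_c=(TE\rtimes G)\big/\big([x,y]-\kappa_c(x,y)\big).$$
Let $\mathsf Z_c$ be its centre, let $\mathcal X_c=\operatorname{Spec}\mathsf Z_c$, and put $e=|G|^{-1}\sum_g g$. We use the following results of [EG, Theorems 1.3, 1.5, 1.7 and §3].

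* We have $\operatorname{gr}\mathsf H_c=\mathbb C[V]\rtimes G$ and $\operatorname{gr}\mathsf Z_c=\mathbb C[V]^G$. Hence $\mathsf H_c$ is finite over $\mathsf Z_c$ and has finite global dimension, and $\mathcal X_c$ is a normal variety of dimension $2n$.
* We have $\mathsf H_c=\operatorname{End}_{\mathsf Z_c}(\mathsf H_ce)$.
* Over the smooth locus $\mathcal X_c^{\rm sm}$, the module $\mathsf H_ce$ is locally free. Its fibres are the simple modules supported there, and each is isomorphic to $R$ as a representation of $G$.

The scheme $\{F=\kappa_c\}\subset\mathbb B$ parametrizes the $\mathsf H_c$-module structures on $R$. Let $\mathcal N_c$ be its affine quotient by $\operatorname{Aut}_GR$, and let $\mathcal N_c^s$ be the open locus of simple modules.

**Lemma 3.1** (compare [EG, §3]). *There is a closed embedding $\mathcal X_c\hookrightarrow\mathcal N_c$ taking $\mathcal X_c^{\rm sm}$ onto $\mathcal N_c^s$. The Zariski tangent spaces of $\mathcal N_c^s$ have dimension $2n$.*

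*Proof.* The family $\mathsf H_ce$ defines a morphism $\mathcal X_c^{\rm sm}\to\mathcal N_c$. It extends to $\mathcal X_c$, since $\mathcal X_c$ is normal and $\mathcal N_c$ is affine. The extension is a section of the morphism $\mathcal N_c\to\mathcal X_c$ that records the action of $\mathsf Z_c$ on the line $R^G$. It is therefore a closed embedding.

The algebra $\mathsf H_c$ is an order in a matrix algebra of size $|G|$. A simple module of dimension $|G|$ therefore lies over the Azumaya locus. That locus is smooth, because $\mathsf H_c$ has finite global dimension [BG, §3]. So every point of $\mathcal N_c^s$ comes from $\mathcal X_c^{\rm sm}$.

The tangent space at a simple module $W$ is $\operatorname{Ext}^1_{\mathsf H_c}(W,W)$. It has dimension $2n$ by the Morita equivalence over $\mathcal X_c^{\rm sm}$. ∎

For $c=0$, the lemma identifies $X$ with a closed subvariety of $\mathcal M_0$, and the free orbits with the simple locus. Hence the free orbits form an open subset of every $\mathcal M_\theta^s$. Also, $Y_\theta\to X$ is projective and is an isomorphism over $X^{\rm sm}$.

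### The rotation

Fix $\theta=\theta_a\in\Theta_S$. Since $\theta$ is real, $a(s^{-1})=\overline{a(s)}$, and so $\kappa_a^\dagger=\kappa_a$. Note that $\theta(U)=\operatorname{tr}(z_a|_U)$ for every subrepresentation $U\subset R$.

Let $\mathbb U\subset\operatorname{Aut}_GR$ be the unitary subgroup. King's form of the Kempf–Ness theorem [Ki, §6] gives continuous bijections
$$\Sigma(0,a)/\mathbb U\longrightarrow\mathcal M_\theta,\qquad \Sigma(a,0)/\mathbb U\longrightarrow\mathcal N_a.\tag{3.1}$$
The map $\mu$ and the homogeneous invariants of positive degree vanish simultaneously only at $0\in\mathbb B$. By homogeneity, the maps (3.1) are therefore proper, and so they are homeomorphisms.

If $p$ is the orthogonal projection onto a submodule, then
$$\operatorname{tr}(p\,\mu(B))=\sum_i\|pB_i(1-p)\|^2 .$$
So a point $B$ in (3.1) is stable, respectively simple, if and only if no nonzero proper subspace of $R$ is invariant under $G$, $B$ and $B^\dagger$.

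At such a point, $\operatorname{Aut}_G(R)/\mathbb C^*$ acts freely and the quotient map is a principal bundle. The Zariski tangent space of the moduli scheme is thus
$$\{A:A\cdot B=0\}\big/[\operatorname{End}_GR,B].$$
An element $A$ is orthogonal to $[\operatorname{End}_GR,B]$ exactly when $\sum_i[A_i,B_i^*]=0$. By (2.2), the tangent space is therefore $T_B$.

Now consider the invertible, real-linear, $\mathbb U$-equivariant map
$$B\longmapsto B'=(B+B^\dagger)/\sqrt2 .$$
By (2.2),
$$F(B')=K+\tfrac12(F-F^\dagger),\qquad K(B')=-\tfrac12(F+F^\dagger).$$
Both $K$ and $\kappa_a$ are fixed by $\dagger$. Separating the $\dagger$-invariant and anti-invariant parts shows that
$$(F(B),K(B))=(0,\kappa_a)\iff(F(B'),K(B'))=(\kappa_a,0).$$
By Corollary 2.3, the rotation maps $\Sigma(0,a)$ onto $\Sigma(a,0)$. It therefore induces a homeomorphism
$$r:\mathcal M_\theta\longrightarrow\mathcal N_a .$$
The pairs $B,B^\dagger$ and $B',B'^\dagger$ have the same linear span. Hence $r(\mathcal M^s_\theta)=\mathcal N_a^s$, and $T_B=T_{B'}$ by (2.6).

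### Proof of (1)

By Lemma 3.1, $\mathcal M_\theta^s$ is homeomorphic to the connected manifold $\mathcal X_a^{\rm sm}$. So it is connected and of pure dimension $2n$. Its Zariski tangent spaces also have dimension $2n$, so it is smooth and irreducible. Its closure is therefore $Y_\theta$, and $r(Y_\theta)=\mathcal X_a$.

Consider the constant 2-form
$$\Omega(A,\tilde A)=\sum_i\operatorname{tr}(A_i\tilde A_{i'})$$
on $\mathbb B$. It is $\operatorname{Aut}_GR$-invariant, and it is skew by (2.1). For $\xi\in\operatorname{End}_GR$ we have
$$\Omega([\xi,B],A)=\operatorname{tr}\big(\xi\,\Lambda(A\cdot B)\big),$$
which vanishes when $A$ is tangent to $\{F=0\}$. So $\Omega$ descends to a closed algebraic 2-form on $\mathcal M_\theta^s$. This form is nondegenerate, because $T_B$ is $\dagger$-stable and $\Omega(A,A^\dagger)=\|A\|^2$.

### Proof of (2)

The subvariety $Y_\theta\smallsetminus\mathcal M^s_\theta$ is homeomorphic to $\operatorname{Sing}\mathcal X_a$, so it has codimension at least two. Hence $\Omega^n$ generates the canonical sheaf of $\widetilde Y_\theta$.

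The ratio of $\Omega^n$ to the standard volume form of $X$ is a unit on $X^{\rm sm}$, hence on $X$. Thus $\widetilde Y_\theta\to X$ is crepant.

Since $\mathcal X_a$ is normal, each of its points has arbitrarily small neighbourhoods whose intersection with $\mathcal X_a^{\rm sm}$ is connected. The same then holds for the pair $(Y_\theta,\mathcal M_\theta^s)$, so $Y_\theta$ is unibranch. Its normalization is thus finite and bijective, hence a homeomorphism.

### Proof of (3)

If $\mathcal X_a$ is smooth, every simple $\mathsf H_a$-module has dimension $|G|$. Hence $\mathcal N_a=\mathcal N_a^s$, and so $\mathcal M_\theta=\mathcal M_\theta^s$. Now apply (1). ∎

## 4. Proof of Theorem A

For a family $\mathcal F$ of constellations, put $\mathcal F_\rho=\operatorname{Hom}_G(\rho,\mathcal F)$ and
$$L_\theta(\mathcal F)=\sum_{\rho\in\operatorname{Irr}G}\theta(\rho)\,c_1(\mathcal F_\rho)\in\operatorname{Pic}\otimes\,\mathbb Q .$$
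If the fibres are $\theta$-semistable, this class is the pullback of the ample GIT class on $\mathcal M_\theta$ [Ki, CI].

Theorem B supplies crepant partial resolutions. We identify them by computing their ample classes over the codimension-two strata of $X$.

### The codimension-two strata

Let $\Gamma$ range over the pointwise stabilizers of the subspaces $V^s$, for $s\in S$. Each $\Gamma$ is a finite subgroup of $\mathrm{SL}_2$ acting transversally to $V^\Gamma$, and
$$S=\bigsqcup_\Gamma(\Gamma\smallsetminus\{1\}).$$
Let $X^\circ\subset X$ be the open set of orbits whose stabilizers are trivial or among these groups. Let $Z\to X^\circ$ be the restriction of $G\text{-Hilb}(V)$, and let $\mathcal U$ be its universal family.

Near a point $v$ with stabilizer $\Gamma$, the map $V/\Gamma\to X$ is étale. Induction from $\Gamma$ to $G$ identifies the pullback of $Z$ locally with $V^\Gamma\times\Gamma\text{-Hilb}(\mathbb C^2)$.

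By the two-dimensional McKay correspondence [GV, IN], $Z\to X^\circ$ is a crepant resolution. Its fibre over $Gv$ is a union of curves $C_{\Gamma,\tau}$, indexed by the nontrivial $\tau\in\operatorname{Irr}\Gamma$. The tautological bundle of $\tau'\in\operatorname{Irr}\Gamma$ has degree $\delta_{\tau\tau'}$ on $C_{\Gamma,\tau}$. Therefore
$$L_\theta(\mathcal U)\cdot C_{\Gamma,\tau}=\theta(\operatorname{Ind}_\Gamma^G\tau).\tag{4.1}$$

As $v$ varies, the curves $C_{\Gamma,\tau}$ form a connected family that sweeps out a divisor. Their numerical class depends only on the conjugacy class of $(\Gamma,\tau)$. Let $D$ be the space of conjugation-invariant rational-valued functions $d(\Gamma,\tau)$ on the pairs with $\tau\neq1$.

**Lemma 4.1.** *The space $\Theta_S$ is a $\mathbb Q$-form of $\mathfrak c$. The maps*
$$\Theta_S\xrightarrow{\ \theta\mapsto L_\theta(\mathcal U)\ }\operatorname{Pic}(Z)_{\mathbb Q}\xrightarrow{\ \deg\ }D$$
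*are isomorphisms. If we put $d(\Gamma,1)=-\sum_{\tau\ne1}d(\Gamma,\tau)\dim\tau$, the inverse of their composite is given by*
$$\theta(\rho)=\sum_\Gamma\frac{|\Gamma|}{|G|}\sum_{\tau\in\operatorname{Irr}\Gamma}d(\Gamma,\tau)\,\dim\operatorname{Hom}_\Gamma(\tau,\rho).\tag{4.2}$$

*Proof.* Frobenius reciprocity gives
$$\theta_a(\operatorname{Ind}_\Gamma^G\tau)=\frac{|G|}{|\Gamma|}\sum_{s\in\Gamma}a(s)\chi_\tau(s).$$
By character orthogonality on each $\Gamma$, the resulting map $\mathfrak c\to D\otimes\mathbb C$ is bijective, with inverse
$$a(s)=\frac1{|G|}\sum_\tau d(\Gamma,\tau)\chi_\tau(s^{-1})\qquad(s\in\Gamma).$$
Substituting this into $\theta_a$ gives (4.2). In particular, $\theta_a$ is rational if and only if $d$ is rational.

By (4.1), it remains to show that $\deg$ is injective. The class group of $X^\circ$ is finite, so every class in $\operatorname{Pic}(Z)_{\mathbb Q}$ is represented by an exceptional $\mathbb Q$-divisor. If all its degrees vanish, this divisor is zero, by negative definiteness on the transversal minimal resolutions. ∎

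By Ito and Reid [IR], the exceptional crepant divisors over $X$ correspond to the conjugacy classes of elements $g$ of age one. The divisor attached to $g$ has centre the image of $V^g$. In a symplectic group the age of $g$ is $\frac12\operatorname{rk}(1-g)$, so all these centres meet $X^\circ$. Since $Z$ is smooth and crepant, all these divisors appear on $Z$.

Consequently, **every prime divisor of a crepant partial resolution $Y$ is a prime divisor of $Z$.** The rational map $Z\dashrightarrow Y$ is defined in codimension one, so a line bundle $L$ on $Y$ has a pullback $L_Z\in\operatorname{Pic}Z$.

**Lemma 4.2.** *Let $L$ be ample on a crepant partial resolution $Y$.*

1. *We have $L_Z\cdot C_{\Gamma,\tau}\ge0$ for all $(\Gamma,\tau)$.*
2. *Let $\theta\in\Theta_S$, and let $\mathcal F$ be a family of $\theta$-semistable constellations on $Z$ with $L_\theta(\mathcal F)=L_Z$. Then $Y\cong\widetilde Y_\theta$, and $Z\dashrightarrow Y$ is a morphism.*

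*Proof.* (1) A multiple of $L_Z$ has base locus of codimension at least two. The curves $C_{\Gamma,\tau}$ sweep out a divisor, so a general one is not contained in this base locus.

(2) Sections of $kL$ pull back to sections of $kL_Z$. Conversely, a section of $kL_Z$ is regular along every prime divisor of $Y$, and so is regular on $Y$ by normality. Hence
$$Y=\operatorname{Proj}\bigoplus_{k\ge0}H^0(Z,kL_Z).$$
By Theorem B(2), the same formula applies to $\widetilde Y_\theta$ with a multiple of its ample GIT class. The family $\mathcal F$ defines a birational morphism $Z\to\widetilde Y_\theta$, under which that class pulls back to $L_\theta(\mathcal F)=L_Z$. So the two graded $\mathbb C[X]$-algebras have isomorphic Veronese subalgebras. ∎

### Proof of Theorem A(1)

Put $d(\Gamma,\tau)=L_Z\cdot C_{\Gamma,\tau}$ and define $\theta$ by (4.2). By Lemma 4.1, $L_\theta(\mathcal U)=L_Z$.

A fibre of $\mathcal U$ is either simple or induced from a $\Gamma$-cluster. In the second case, a proper submodule is induced from a proper $\Gamma$-stable ideal of the cluster. Such an ideal contains no trivial representation of $\Gamma$. By Lemma 4.2(1), $\theta(\operatorname{Ind}\tau)\ge0$ for every $\tau\ne1$, so the fibre is $\theta$-semistable.

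Lemma 4.2(2) gives $Y\cong\widetilde Y_\theta$, and Theorem B(2) gives the homeomorphism. ∎

### Proof of Theorem A(2)

Assume now that $Y$ is smooth. The morphism $Z\to Y$ just obtained is birational and crepant between smooth varieties, so it is an open immersion. Its image is $\pi^{-1}(X^\circ)$, whose complement has codimension at least two. Thus $\operatorname{Pic}Y=\operatorname{Pic}Z$.

Part (2) is the case $\mathcal F=\mathcal U$ of the next proposition.

**Proposition 4.3.** *Let $\mathcal F$ be a family of constellations on $Z$ such that $\theta\mapsto L_\theta(\mathcal F)$ is an isomorphism $\Theta_S\to\operatorname{Pic}(Y)_{\mathbb Q}$. Let $\mathcal C\subset\Theta_S$ be the preimage of the ample cone. Suppose the fibres of $\mathcal F$ are $\theta$-semistable for all $\theta\in\mathcal C$.*

*Then every $\theta\in\mathcal C$ is generic, and $Y\cong\mathcal M_\theta$ with a universal family extending $\mathcal F$.*

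*Proof.* Call $\theta_a\in\mathcal C$ *good* if $\mathcal X_a$ is smooth. Ginzburg and Kaledin proved that if $X$ has a projective crepant resolution, then $\mathcal X_c$ is smooth for general $c\in\mathfrak c$ [GK, Corollary 1.21]. Since $\mathcal C$ is an open cone in a $\mathbb Q$-form of $\mathfrak c$, the good parameters are dense in $\mathcal C$.

If $\theta$ is good, then Lemma 4.2(2) and Theorem B(3) show that $\theta$ is generic and $Y\cong\mathcal M_\theta$. After twisting by a line bundle, the universal family restricts to $\mathcal F$ on $Z$. It is locally free, so it equals the direct image $\overline{\mathcal F}$ of $\mathcal F$ under $Z\hookrightarrow Y$. In particular, it does not depend on the good parameter $\theta$.

It remains to show that every $\theta\in\mathcal C$ is good. Let $U$ be a nonzero proper submodule of a fibre of $\overline{\mathcal F}$. The linear function $\theta\mapsto\theta(U)$ is positive on a dense subset of the open cone $\mathcal C$, hence on all of $\mathcal C$.

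So for every $\theta=\theta_a\in\mathcal C$, the family $\overline{\mathcal F}$ defines a morphism $Y\to\mathcal M^s_\theta$. Since $Y$ is proper over $X$, its image is all of $Y_\theta$. Thus $Y_\theta=\mathcal M_\theta^s$, and $\mathcal X_a$ is smooth by Theorem B(1). ∎

### Proof of Theorem A(3)

We check the hypotheses of Proposition 4.3 for $\mathcal F=\mathcal P|_Z$. We use the standard argument for tilting bundles over one-dimensional fibres, as in [VdB].

By [BK, Proposition 2.2], the functor $R\Gamma(\mathcal P\otimes-)$ is an equivalence $D^b(Y)\to D^b(\mathbb C[V]\rtimes G)$. Its inverse $\Psi$ is a derived tensor product, so it sends modules to complexes in degrees at most $0$.

Let $W$ be a finite-dimensional module supported over a point $x\in X^\circ$. Then $\Psi W$ is supported on $\pi^{-1}(x)$, which has dimension at most one. The spectral sequence with terms $H^p(\mathcal P\otimes\mathcal H^k(\Psi W))$ converges to $W$ and has only the columns $p=0,1$, so it degenerates. Hence $R\Gamma(\mathcal P\otimes\mathcal H^k(\Psi W))=0$ for $k\le-2$. It follows that $\Psi W$ has cohomology only in degrees $-1$ and $0$.

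The virtual bundle $\sum_\rho\theta(\rho)\mathcal P_\rho$ has rank zero. Riemann–Roch therefore gives
$$\theta(W)=\sum_\rho\theta(\rho)\,\chi(\mathcal P_\rho\otimes\Psi W)=L_\theta(\mathcal P)\cdot[\Psi W],\tag{4.3}$$
where $[\Psi W]$ is the alternating sum of the support 1-cycles of the cohomology sheaves.

Suppose $\theta\in\Theta_S$ and $L_\theta(\mathcal P)=0$. Applying (4.3) to $W=\operatorname{Ind}(\tau\otimes\mathcal O_v)$ gives $\theta(\operatorname{Ind}\tau)=0$ for all $(\Gamma,\tau)$. By Lemma 4.1, $\theta=0$. So $\theta\mapsto L_\theta(\mathcal P)$ is injective, and it is bijective by the dimension count in that lemma.

Now suppose $L_\theta(\mathcal P)$ is ample. Let $y\in Z$, and let $U$ be a nonzero proper submodule of the fibre $\mathcal P_y$. The triangle
$$\Psi U\to\mathcal O_y\to\Psi(\mathcal P_y/U)$$
shows that $\mathcal H^{-1}(\Psi U)=0$, so $\Psi U$ is a sheaf. Its support is not finite, since otherwise $|G|$ would divide $\dim U$. Hence $[\Psi U]$ is a nonzero effective cycle, and $\theta(U)>0$ by (4.3).

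Proposition 4.3 now applies. The universal family it produces is $\mathcal P$, because both are locally free and they agree on $Z$. ∎

## 5. Proof of Theorem C

Put
$$v_1=\tfrac16(1,5,0,0),\quad v_2=\tfrac18(0,0,1,7),\quad v_3=\tfrac12(1,0,1,0),\quad v_4=\tfrac12(0,1,0,1).$$
The lattice of exponents of $G$-invariant Laurent monomials is
$$M=\{\lambda\in\mathbb Z^4:\lambda_1\equiv\lambda_2\ (6),\quad \lambda_3\equiv\lambda_4\ (8),\quad \lambda_1\equiv\lambda_3\ (2)\}.$$
It has index $96$ in $\mathbb Z^4$, and it has the basis
$$(1,1,1,1),\quad(6,0,0,0),\quad(0,0,8,0),\quad(-1,-1,1,1).$$
Let $N$ be its dual lattice, and let $\Delta=\operatorname{conv}(e_1,\dots,e_4)$ be the junior simplex. A regular unimodular triangulation of $\Delta$ defines a projective crepant resolution of $X$.

### The resolution

**Lemma 5.1.** *The vectors $v_1,\dots,v_4$ form a basis of $N$. Their convex hull belongs to a regular unimodular triangulation of $\Delta$.*

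*Proof.* The coordinates $(\xi,\eta,\zeta)=(6u_1,\,8u_3,\,u_3+u_4-u_1-u_2)$ identify $N\cap\{\sum u_i=1\}$ with $\mathbb Z^3$. In these coordinates
$$\Delta=\operatorname{conv}\{(0,0,-1),(6,0,-1),(0,0,1),(0,8,1)\},$$
$$v_1=(1,0,-1),\quad v_2=(0,1,1),\quad v_3=(3,4,0),\quad v_4=(0,0,0).$$
The determinant of $v_1,v_2,v_3$ is $-1$, which proves the first claim. The slice $\zeta=0$ of $\Delta$ is the rectangle $Q=[0,3]\times[0,4]$.

Start from the simplex $v_1v_2v_3v_4$ and add lattice points one at a time, joining each to the boundary triangles visible from it. Such a *placing triangulation* is regular [DRS, §4.3]. It stays unimodular provided each new point has lattice distance one from every facet that it sees. We add the points in three stages.

*Stage 1.* Add $(1,1,0)=v_1+v_2-v_4$. It sees only the facet opposite $v_4$, at distance one.

*Stage 2.* The current polytope is $\operatorname{conv}(\Pi,v_1,v_2)$, where $\Pi\subset Q$ is a lattice polygon containing the midpoint of $v_1v_2$. It is the union of two pyramids over $\Pi$. Its facet inequalities are obtained by extending each primitive edge inequality of $\Pi$ so that it vanishes at $v_1$ or at $v_2$. These extensions are integral, because $v_1$ and $v_2$ have height $\mp1$.

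If $\Pi\ne Q$, choose a lattice point $z\in Q\smallsetminus\Pi$ with $\operatorname{conv}(\Pi,z)$ minimal under inclusion. Then $z$ is the only new lattice point of this polygon. By Pick's theorem, $z$ has distance one from each edge of $\Pi$ that it sees, and hence from each facet that it sees. Repeat until $\Pi=Q$.

*Stage 3.* The current polytope is the convex hull of
$$Q,\qquad[\alpha,\beta]\times\{0\}\times\{-1\},\qquad\{0\}\times[\gamma,\delta]\times\{1\},$$
initially with $\alpha=\beta=\gamma=\delta=1$. Inside $\Delta$ it is cut out by
$$\xi+\alpha\zeta\ge0,\quad \xi+(\beta-3)\zeta\le3,\quad \eta-\gamma\zeta\ge0,\quad \eta+(4-\delta)\zeta\le4 .$$
Extending either interval by one unit adds a point that violates exactly one of these inequalities, by exactly one. Repeat until the intervals are $[0,6]$ and $[0,8]$. ∎

Let $Y$ be the resulting resolution. Its fan contains the maximal cone $\sigma=\operatorname{cone}(v_1,\dots,v_4)$.

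### Height functions

A *height function* is a map $h=(h_1,\dots,h_4):\mathbb Z^4\to\mathbb Z^4$ such that each $h_k$ is nondecreasing in every coordinate and
$$h_k(m+\lambda)=h_k(m)+\langle\lambda,v_k\rangle\qquad(\lambda\in M).$$
This is a form of Logvinenko's reductor condition [Lg]. We regard a subset of $\mathbb Z^4$ as a graph, with edges joining points that differ by some $e_i$.

**Lemma 5.2.** *On each connected component of a level set of a height function, any two values of $m_4$ differ by at most $4$. Every level set is disconnected.*

*Proof.* Write $v_k=\frac1r(e_p+(r-1)e_q)$, where $(r;p,q)$ is respectively
$$(6;1,2),\quad(8;3,4),\quad(2;1,3),\quad(2;2,4).$$
In a coordinate $m_i$ with $i\ne p,q$, the function $h_k$ is monotone and periodic, hence constant. Since $(1,1,1,1)\in M$, we get $h_k=m_q+g(m_p-m_q)$ with $g:\mathbb Z\to\mathbb Z$ nondecreasing.

The lattice $M$ contains a vector with $(\lambda_p,\lambda_q)=(r,0)$, namely $6e_1$, $8e_3$ or $2e_1+2e_2$. So $g(t+r)=g(t)+1$, and $g$ has exactly one jump in each period. Therefore
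$$h_k(m)=\big\lfloor(\ell_k(m)+\varepsilon_k)/r\big\rfloor$$
for some $\varepsilon_k\in\mathbb Z$, where
$$\ell_1=m_1+5m_2,\quad \ell_2=m_3+7m_4,\quad \ell_3=m_1+m_3,\quad \ell_4=m_2+m_4 .$$
A level set is thus obtained by confining $\ell_1,\dots,\ell_4$ to intervals of $6,8,2,2$ consecutive integers. Note that
$$2m_4=\ell_1+\ell_2-\ell_3-5\ell_4.\tag{5.1}$$

Suppose $m$ and $m+e_4$ both lie in the level set. Then $\ell_2(m)$ and $\ell_4(m)$ take their smallest allowed values. By (5.1), $2m_4$ lies in a fixed set of $7$ consecutive integers, so there are at most $4$ possibilities for $m_4$. This proves the first claim.

The map $(\ell_1,\dots,\ell_4)$ has determinant $\pm2$, and its image consists of the vectors for which the right side of (5.1) is even. On our box, that expression takes $19$ consecutive values. So $m_4$ takes at least $9$ values on the level set. By the first claim, the level set is disconnected. ∎

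### Proof of (1)

The McKay quiver has vertex set $\mathbb Z^4/M$ and arrows $[m]\to[m+e_i]$. For a real function $f$ on the arrows, let $\partial f$ be inflow minus outflow. Let $u(f)\in\mathbb R^4$ record the sum of $f$ over the arrows of each type $i$. Put
$$P_\theta=\{u(f):f\ge0,\ \partial f=\theta\}.$$

The semi-invariants of weight $k\theta$ are spanned by the monomials in the arrows whose exponent $f$ satisfies $\partial f=k\theta$. On the family of free orbits of points $x\in(\mathbb C^*)^4$, such a monomial restricts to $x^{u(f)}$. Hence $\widetilde Y_\theta$ is the toric variety of the inner normal fan of $P_\theta$. This is the description given in [CMT], and it does not require $\theta$ to be generic.

Suppose $\widetilde Y_\theta\cong Y$ over $X$. Then the two fans agree, so $P_\theta$ has a vertex $u(f)$ with tangent cone $\sigma^\vee$.

Consider walks in $\mathbb Z^4$ with the following steps. Every forward step $m\to m+e_i$ is allowed. A backward step is allowed exactly when $f$ is positive on the corresponding arrow. Call a walk a *cycle* if its displacement lies in $M$.

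If $f'\ge0$ and $\partial f'=\theta$, then $f'-f$ is a circulation that is nonnegative wherever $f$ vanishes. It is therefore a nonnegative combination of cycles. Conversely, a small positive multiple of any cycle can be added to $f$. So **the displacements of cycles generate the cone $\sigma^\vee$.**

Define
$$h_k(m)=\min\{\langle\lambda,v_k\rangle:\lambda\in M\text{ is reachable from }m\}.$$
Some $\lambda\in M$ is reachable from $m$ by forward steps. Also, $m$ is reachable from some $\lambda'\in M$, and then $\lambda-\lambda'\in\sigma^\vee$ for every $\lambda\in M$ reachable from $m$. So the minimum exists.

Each $h_k$ is nondecreasing along every allowed step, and $h$ is a height function. The reverse of an allowed backward step is also allowed, so $h$ is constant along backward steps.

The vector
$$\lambda_0=(-35,\,7,\,35,\,-5)\in M$$
pairs to $0,0,0,1$ with $v_1,\dots,v_4$. It is thus the primitive generator of an extremal ray of $\sigma^\vee$. Hence some cycle has displacement $t\lambda_0$ for an integer $t\ge1$.

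Along this cycle, $h_1,h_2,h_3$ are constant and $h_4$ increases by $t$. So $h$ changes at most $t$ times, always at forward steps. After a cyclic shift, the cycle consists of at most $t$ walks inside level sets of $h$, each followed by one forward step.

By Lemma 5.2, each of these walks decreases $m_4$ by at most $4$. Forward steps do not decrease $m_4$. So the total change in $m_4$ is at least $-4t$. But the total change is $-5t$, a contradiction.

### Proof of (2)

Let $\mathcal F$ be a family of constellations on $Y$. Let $y$ be the torus-fixed point of $\sigma$, and let $D_k\ni y$ be the divisor of $v_k$. By Galois descent, the generic fibre of $\mathcal F$ is $\mathbb C(V)$. So the stalk at $y$ has the form
$$\bigoplus_{\chi\in\mathbb Z^4/M}\mathcal O_{Y,y}\,\varphi_\chi\subset\mathbb C(V),$$
with $\varphi_\chi$ of weight $\chi$. Put $h_k(m)=\operatorname{ord}_{D_k}(x^m/\varphi_{[m]})$.

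We have $x_i\varphi_{[m]}=w\,\varphi_{[m+e_i]}$ for some $w\in\mathcal O_{Y,y}$, and
$$\operatorname{ord}_{D_k}w=h_k(m+e_i)-h_k(m).$$
Thus $h$ is a height function, and $w(y)=0$ whenever $h(m+e_i)\ne h(m)$.

Since the $v_k$ form a basis of $N$, the level set $h^{-1}(0)$ is a set of representatives for $\mathbb Z^4/M$. Its connected components span direct summands of the fibre of $\mathcal F$ at $y$. By Lemma 5.2 there are at least two components, so this fibre is decomposable. It therefore cannot be the image of the skyscraper sheaf $\mathcal O_y$ under an equivalence.

### Higher dimensions

For $n>4$, let $G$ act trivially on the extra coordinates. This replaces $P_\theta$ by $P_\theta\times\mathbb R_{\ge0}^{n-4}$, so (1) persists. Statement (2) follows by restricting a family to $Y\times\{0\}$. ∎

Two questions are not settled here. The first is whether $Y_\theta$ in Theorem B is always normal. The second is whether a quotient $\mathbb C^n/G$ that has projective crepant resolutions always has at least one that is a moduli space of constellations.

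## References

[BC] G. Bellamy, A. Craw, *Birational geometry of symplectic quotient singularities*, Invent. Math. 222 (2020).

[BG] K. Brown, K. Goodearl, *Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension*, J. Algebra 198 (1997).

[BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004); arXiv:math/0401002.

[BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

[BT] T. Becker, R. Terpereau, *Moduli spaces of (G,h)-constellations*, arXiv:1203.2937.

[CI] A. Craw, A. Ishii, *Flops of G-Hilb and equivalences of derived categories by variation of GIT quotient*, Duke Math. J. 124 (2004).

[CMT] A. Craw, D. Maclagan, R. Thomas, *Moduli of McKay quiver representations I: the coherent component*, Proc. London Math. Soc. 95 (2007).

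[DRS] J. De Loera, J. Rambau, F. Santos, *Triangulations*, Springer, 2010.

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[GK] V. Ginzburg, D. Kaledin, *Poisson deformations of symplectic quotient singularities*, Adv. Math. 186 (2004); arXiv:math/0212279.

[GV] G. Gonzalez-Sprinberg, J.-L. Verdier, *Construction géométrique de la correspondance de McKay*, Ann. Sci. École Norm. Sup. 16 (1983).

[H1] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[H2] M. Haiman, *Combinatorics, symmetric functions, and Hilbert schemes*, Current Developments in Mathematics 2002.

[IIN] A. Ishii, Y. Ito, Á. Nolla de Celis, *On G/N-Hilb of N-Hilb*, arXiv:1108.2310.

[IN] Y. Ito, I. Nakamura, *McKay correspondence and Hilbert schemes*, Proc. Japan Acad. Ser. A 72 (1996).

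[IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of SL(3,C)*, in Higher-dimensional complex varieties, de Gruyter, 1996.

[Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[Kr] P. Kronheimer, *The construction of ALE spaces as hyper-Kähler quotients*, J. Differential Geom. 29 (1989).

[Lg] T. Logvinenko, *Natural G-constellation families*, Doc. Math. 13 (2008).

[Lo] I. Losev, *On Procesi bundles*, Math. Ann. 359 (2014).

[VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).

[Ve] M. Verbitsky, *Hyperholomorphic bundles over a hyperkähler manifold*, J. Algebraic Geom. 5 (1996).

[Y1] R. Yamagishi, *Moduli of G-constellations and crepant resolutions I: the abelian case*, arXiv:2209.11900.

[Y2] R. Yamagishi, *Moduli of G-constellations and crepant resolutions II: the Craw–Ishii conjecture*, arXiv:2209.11901.
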